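\documentclass{amsart}
\usepackage{amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Arbitrary viscosity solutions of two-phase problems]
{Regularity of the free boundary for arbitrary viscosity solutions of
two-phase problems and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

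\begin{abstract}
We prove partial regularity of the free boundary for every viscosity solution
of a two-phase inhomogeneous problem in divergence form. No flatness,
non-degeneracy or minimality is assumed. The negative phase has locally finite
perimeter, and the free boundary is $C^{1,\gamma}$ near each point of its
reduced boundary. We also compute the first variation of the energy. For the
Laplacian, this characterizes the viscosity solutions which are variational.
In the plane, an interface between two connected phases has no singular
points. In particular, every viscosity solution of the Prandtl-Batchelor
problem with a single eddy is classical.
\end{abstract}

\maketitle

\section{Introduction and Statements of the Main Theorems}

Caffarelli's theory of two-phase problems shows that Lipschitz or flat free
boundaries are $C^{1,\gamma}$ \cite{C1,C2}. It then verifies flatness, almost
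everywhere, for one particular solution, obtained by Perron's method
\cite{C3}. De Silva, Ferrari and Salsa \cite{DFS1,DFS2} completed this program
for divergence form equations with H\"older coefficients and distributed
sources. For other solutions, partial regularity has rested on a
distributional or variational formulation of the problem \cite{AC,W1,W2,KW}.
Recently Abedin, Feldman and Stinson \cite{AFS} proved that the two extremal
viscosity solutions of the one-phase problem are variational, and described
their singular points in the plane. Here we treat \emph{all} viscosity
solutions. To our knowledge, the results are new already for the one-phase
problem and the Laplacian.\smallskip

We work in the setting of \cite{DFS2}. Let $\Omega\subset\R^n$, $n\ge2$, be a
domain and let $f\in L^\infty(\Omega)$. Let $A\in C^{0,\bar\gamma}(\Omega)$,
$0<\bar\gamma<1$, be a symmetric matrix with $\lambda I\le A\le\Lambda I$,
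$\lambda>0$. We write $\LL=\dv(A\nabla\cdot)$ and
$|\nabla_Au|^2=\la A\nabla u,\nabla u\ra$, and we study
\begin{equation}\label{FB}
\begin{cases}
\LL u=f & \text{in }\Omega^+(u)=\{u>0\},\\
\LL u=f & \text{in }\Omega^-(u)=\{u\le0\}^\circ,\\
|\nabla_Au^+|^2-|\nabla_Au^-|^2=1 & \text{on }F(u)=\p\{u>0\}\cap\Omega.
\end{cases}
\end{equation}

\begin{defn}\label{visc}
A function $u\in C(\Omega)$ is a \emph{viscosity solution} of \eqref{FB} if
$\LL u=f$ weakly in $\Omega^\pm(u)$ and the following holds. Let $B$ be a ball
centered at $x_0\in F(u)$, and let
$v\in C^{1,\bar\gamma}(\overline{B^+(v)})\cap
C^{1,\bar\gamma}(\overline{B^-(v)})$, where $F(v)$ is a $C^2$ hypersurface
through $x_0$ separating $B^+(v)$ from $B^-(v)$. If $v\ge u$ (resp.\ $v\le u$)
near $x_0$, then
\[
|\nabla_Av^+(x_0)|^2-|\nabla_Av^-(x_0)|^2\ge1\qquad(\text{resp. }\le1).
\]
\end{defn}

Viscosity solutions are locally Lipschitz (see \cite{CJK,MP} and
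\cite[Section 1]{DFS2}). Our statements are local, so we assume
$\Lip(u)<\infty$. We call a constant \emph{universal} if it depends only on
$n,\lambda,\Lambda,\bar\gamma$ and on bounds for $\Lip(u)$ and for
\[
\kappa:=[A]_{C^{0,\bar\gamma}}+\|f\|_{L^\infty}.
\]
We shall use the main result of \cite{DFS2}.

\begin{thm}[{\cite[Theorem 1.4]{DFS2}}]\label{DFS}
There are universal $\bar\delta,\gamma\in(0,1)$ with the following property.
Let $u$ be a viscosity solution in $B_1$, with $u\le0$ in
$\{x_n\le-\bar\delta\}$ and $u>0$ in $\{x_n>\bar\delta\}$. Then
$F(u)\cap B_{1/2}$ is a $C^{1,\gamma}$ graph in the $e_n$ direction.
\end{thm}

A point of $F(u)$ is \emph{regular} if, near it, $F(u)$ is a $C^{1,\gamma}$
hypersurface with $\Omega^+(u)$ on one side and $\Omega^-(u)$ on the other.
Let $R(u)$ be the set of regular points. Let $\Sigma(u)$ be the set of points
of $F(u)\setminus R(u)$ at which $\Omega^-(u)$ has positive upper Lebesgue
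density. Our main theorem is the following.

\begin{thm}[Partial regularity]\label{main}
Let $u$ be any viscosity solution of \eqref{FB} in $B_1$. Then $\Omega^-(u)$
has locally finite perimeter and its reduced boundary is exactly $R(u)$.
Moreover $\Hn(\Sigma(u))=0$ and, with $C$ universal,
\[
\Hn(R(u)\cap B_r(x))\le Cr^{n-1}\qquad\text{whenever }B_{2r}(x)\subset B_1.
\]
\end{thm}

Thus the measure theoretic interface between the phases is a $C^{1,\gamma}$
hypersurface up to an $\Hn$-null set. This is false for the topological
interface, which can have positive Lebesgue measure (Example \ref{ex2}). We
also show that the hypothesis of Theorem \ref{DFS} is needed only in measure.

\begin{thm}[Flatness in measure implies $C^{1,\gamma}$]\label{flat}
There are universal $\bar\eps,\bar\rho>0$ such that, if $u$ is a viscosity
solution in $B_1$ and
\[
\big|\big(\Omega^-(u)\,\triangle\,\{x_n<0\}\big)\cap B_1\big|\le\bar\eps,
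\]
then every point of $F(u)\cap B_{\bar\rho}$ is regular.
\end{thm}

Finer information on $\Sigma(u)$ requires a monotonicity formula. Here there
is a classical obstruction. For $0<\beta<\alpha\le1$, the function
$\alpha x_n^++\beta x_n^-$ is a viscosity solution for the Laplacian, but it
is not a critical point of the energy. We prove that this is the only
obstruction.

\begin{defn}
A point $x_0\in F(u)$ is a \emph{wedge point} if $\Omega^-(u)$ has density
zero at $x_0$ and
\[
u(x)=\alpha\la x-x_0,\nu\ra^++\beta\la x-x_0,\nu\ra^-+o(|x-x_0|),
\]
with $|\nu|=1$, $\alpha>0$ and $0\le\beta\le\alpha$. The set of wedge points
is $W(u)$. We say that $u$ is \emph{balanced} if $\alpha=\beta$ at
$\Hn$-a.e.\ point of $W(u)$.
\end{defn}

For a Lipschitz vector field $X$ with compact support, set
\[
I_u(X):=\int\big(|\nabla_Au|^2-\chi_{\Omega^-(u)}\big)\dv X
-2\la DX\,A\nabla u,\nabla u\ra .
\]
When $A$ is constant, this is the first domain variation of
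$\int|\nabla_Au|^2+1-\chi_{\Omega^-(u)}$.

\begin{thm}[First variation]\label{var}
Let $u$ be any viscosity solution in $B_4$, with $0\in F(u)$. Then $W(u)$ is
countably $(n-1)$-rectifiable. For every Lipschitz field $X$ vanishing outside
$B_1$,
\[
\Big|I_u(X)-\int_{W(u)}\la A\nu,\nu\ra(\alpha^2-\beta^2)\la X,\nu\ra\,d\Hn\Big|
\le C\kappa\Lip(X),
\]
with $C$ universal.
\end{thm}

For $\kappa=0$ this is an identity, and it decides which viscosity solutions
are variational.

\begin{cor}\label{corvar}
Let $A\equiv I$ and $f\equiv0$. A viscosity solution satisfies $I_u\equiv0$ if
and only if it is balanced. If it is balanced and nonnegative, then the whole
of $F(u)$ is rectifiable and has locally finite $\Hn$ measure.
\end{cor}

The last assertion uses the theorem of Kriventsov and Weiss \cite{KW}. They
conjectured that the free boundary of a general viscosity solution need not
have $\sigma$-finite measure. Example \ref{ex1} confirms this for solutions in
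the sense of Definition \ref{visc}.

\begin{thm}[Size of the singular set]\label{sing}
Let $u$ be a balanced viscosity solution of \eqref{FB}. Then
$\Sigma(u)=\emptyset$ if $n=2$, and $\dim_{\mathcal H}\Sigma(u)\le n-3$ if
$n\ge3$.

In particular, let $u$ be any viscosity solution such that $\Omega^-(u)$ has
positive upper density at each point of $F(u)$. Then $F(u)$ is $C^{1,\gamma}$
outside a relatively closed set of dimension at most $n-3$, which is empty if
$n=2$.
\end{thm}

The bound is attained by cylinders over the three dimensional cone of Alt and
Caffarelli \cite{AC}. In the plane, the Lipschitz hypothesis of
\cite[Theorem 1.5]{DFS2} can be replaced by a purely topological one.

\begin{thm}[Connected phases imply $C^{1,\gamma}$]\label{plane}
Let $n=2$ and let $u$ be any viscosity solution of \eqref{FB}. Assume that
$\Omega^+(u)$ and $\Omega^-(u)$ are connected and that
$F(u)\subset\p\Omega^-(u)$. Then every point of $F(u)$ is regular.
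\end{thm}

For instance, a free boundary which is just a Jordan curve between the two
phases is $C^{1,\gamma}$.\smallskip

The difficulty is that $u^+$ may degenerate. Linear growth is available only
next to a ball contained in $\Omega^-(u)$, and only at the scale of that ball.
Our starting point is that this suffices to bound the perimeter of
$\Omega^-(u)$ by the boundary measure $\mu$ of $\LL u^+$. That inequality
replaces non-degeneracy throughout. It implies that the boundary part of the
first variation has a bounded density with respect to $\mu$, and we compute
this density by blow-up.

Several tools are borrowed. The barrier in Lemma \ref{nd} is the usual one
(compare \cite[Lemma 2.1]{DFS2}), and the energy estimate on the strips
$\{0<u<t\}$ is as in \cite{C3}. The proof of Lemma \ref{dens} is De Giorgi's
argument for minimal boundaries. The use of $\int u|D^2u|^2$ to obtain
rectifiability comes from Lewis and Vogel \cite{LV}, see also \cite{HLMN}. For
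the Laplacian, the rectifiability of $W(u)$ could also be derived from
\cite{AHM}. The monotonicity formula and the bound $n-3$, for weak solutions
of the one-phase problem, are due to Weiss \cite{W1}. Jerison and Kamburov
\cite{JK} used connectedness to study planar one-phase solutions which are
assumed to be classical.

We do not know whether the dimension bound of Theorem \ref{sing} holds for
solutions which are not balanced.\smallskip

Section 2 contains the perimeter inequality and its first consequences.
Theorems \ref{main} and \ref{flat} are proved in Section 3. In Section 4 we
compute the first variation, treating non-degenerate and degenerate points
separately. Theorem \ref{sing} is proved in Section 5, and the examples are in
Section 6. In Section 7 we prove Theorem \ref{plane} and apply it to the
Prandtl-Batchelor model.

\section{Non-degeneracy and perimeter}

From now on ``solution'' means viscosity solution of \eqref{FB}, and
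\[
E=\Omega^-(u),\qquad F=F(u),\qquad d=\dist(\cdot,F),\qquad
\EE=|\nabla u|^2+\chi_E.
\]
The domain is the disjoint union of $\{u>0\}$, $E$ and $F$. Also $\EE=0$
a.e.\ on $F$. The class of problems \eqref{FB} is invariant under the
rescalings $u(x_0+rx)/r$, which multiply $\kappa$ by at most $r^{\bar\gamma}$
when $r\le1$. It is also invariant under linear changes of variables.

Let $\varphi$ be Lipschitz with compact support. Testing the equation in
$\{u>0\}$ with $\varphi\min\{u^+/t,1\}$ gives
\begin{equation}\label{strip}
\frac1t\int_{\{0<u<t\}}|\nabla_Au|^2\varphi
=-\int_{\{u>0\}}\min\{u/t,1\}\big(\la A\nabla u,\nabla\varphi\ra+f\varphi\big).
\end{equation}
Hence, as $t\to0$, the measures $t^{-1}\chi_{\{0<u<t\}}|\nabla_Au|^2dx$
converge weakly to
\[
\mu:=\LL u^+-f\chi_{\{u>0\}}.
\]
So $\mu$ is a nonnegative measure supported on $F$. Taking for $\varphi$ a
cutoff function,
\begin{equation}\label{growth}
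\mu(B_r(x))\le Cr^{n-1}\qquad\text{if }B_{2r}(x)\subset\Omega,\ r\le1.
\end{equation}
We set $\theta(x,r)=r^{1-n}\mu(B_r(x))$ and
$\theta^*(x,r)=\sup_{s\le r}\theta(x,s)$.

\begin{lem}\label{green}
If $u(x)\le0$, $r\le1$ and $B_{2r}(x)\Subset\Omega$, then
\[
\sup_{B_r(x)}u^+\le Cr\big(\theta^*(x,2r)+r\big).
\]
\end{lem}

\begin{proof}
Let $\LL h=0$ in $B_{2r}(x)$, with $h=u^+$ on the boundary, and let $G$ be the
Green function of this ball. Then
\[
u^+=h-\int G(\cdot,y)\,d\mu(y)+O(r^2).
\]
In particular $u^+\le h+Cr^2$. The classical bounds for $G$ \cite{LSW} imply
that $G(x,y)\le Cr^{1/2}|x-y|^{3/2-n}$ for every $n\ge2$. Since $u^+(x)=0$,
summing over dyadic annuli we get $h(x)\le Cr\theta^*(x,2r)+Cr^2$. We conclude
by the Harnack inequality for $h$.
\end{proof}

\begin{lem}[Non-degeneracy]\label{nd}
There are universal $c,r_0>0$ such that, if $y\in E$, $r=d(y)\le r_0$ and
$B_{5r}(y)\subset\Omega$, then
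\[
\mu(B_{4r}(y))\ge cr^{n-1}.
\]
\end{lem}

\begin{proof}
We have $B_r(y)\subset E$, and there is $x_0\in F\cap\p B_r(y)$. Let
$M=\sup_{B_{2r}(y)}u^+>0$ and solve
\[
\LL v=-\|f\|_{L^\infty}\ \text{ in }B_{2r}(y)\setminus\overline{B_r(y)},\qquad
v=0\ \text{ on }\p B_r(y),\qquad v=M\ \text{ on }\p B_{2r}(y).
\]
Then $v>0$ in the annulus. Extend $v$ by zero to $B_r(y)$. Since
$\LL u^+\ge-\|f\|_{L^\infty}$, we have $u\le u^+\le v$. By the
$C^{1,\bar\gamma}$ estimates up to the boundary \cite{GT}, $v$ is admissible
in Definition \ref{visc}, and
\[
1\le|\nabla_Av^+(x_0)|\le C(M/r+r).
\]
Thus $M\ge cr$ if $r_0$ is small, and Lemma \ref{green} gives
$\theta^*(y,4r)\ge c$. Finally $\mu(B_r(y))=0$, so that
$\theta^*(y,4r)\le r^{1-n}\mu(B_{4r}(y))$.
\end{proof}

\begin{lem}\label{layer}
For every nonnegative $\varphi\in C_c(\Omega)$,
\begin{equation}\label{layer1}
\limsup_{t\to0}\frac1t\int_{\{d<t\}}\EE\,\varphi\le C\int\varphi\,d\mu .
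\end{equation}
If $B_{\rho+1}\subset\Omega$, then with $C_\rho$ depending on $\rho$ and on
universal constants,
\begin{equation}\label{layer2}
\int_{B_\rho\cap\{d<t\}}\EE\le C_\rho t\qquad\text{for all }t>0.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $t$ is small. In $\{u>0\}\cap\{d<t\}$ we have
$0<u<\Lip(u)\,t$, so this part of both integrals is controlled by
\eqref{strip}. In $E$ we have $\EE\le C$. Let
$\varphi_s(x)=\sup_{B_s(x)}\varphi$. By Lemma \ref{nd} and Fubini's theorem,
for $s\le t$,
\[
\int_{E\cap\{s/2\le d<s\}}\varphi
\le Cs^{1-n}\int\varphi(y)\,\mu(B_{4s}(y))\,dy
\le Cs\int\varphi_{4t}\,d\mu .
\]
Summing over $s=2^{-k}t$ gives \eqref{layer1}. The same computation with
$\varphi=\chi_{B_\rho}$, together with \eqref{growth}, gives \eqref{layer2}.
\end{proof}

\begin{prop}[Perimeter inequality]\label{per}
The set $E$ has locally finite perimeter in $\Omega$, and
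$|D\chi_E|\le C\mu$ with $C$ universal.
\end{prop}

\begin{proof}
The functions $\chi_E\min\{d/t,1\}$ are locally Lipschitz and converge to
$\chi_E$. Their gradients are bounded by $t^{-1}\chi_{E\cap\{d<t\}}$. Apply
\eqref{layer1} and the lower semicontinuity of the variation.
\end{proof}

\begin{lem}[Density]\label{dens}
If $x\notin E$, $B_r(x)\subset\Omega$ and $r\le r_0$, with $r_0$ universal,
then $|B_r(x)\setminus E|\ge cr^n$.
\end{lem}

\begin{proof}
Let $v(s)=|B_s(x)\setminus E|$. This is positive, because $x$ is in the
closure of the open set $\{u>0\}$. Both $\nabla u^+$ and $\chi_{\{u>0\}}$ are
bounded and vanish in $E$. Testing the definition of $\mu$ with radial
cutoffs, we find
\[
\mu(B_s(x))\le C\big(v'(s)+v(s)\big)\qquad\text{for a.e. }s.
\]
By the isoperimetric inequality and Proposition \ref{per}, for a.e.\ $s$,
\[
c\,v(s)^{\frac{n-1}n}\le|D\chi_E|(B_s(x))+v'(s)\le C\big(v'(s)+v(s)\big).
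\]
For $s\le r_0$ the last term is absorbed on the left. Hence $(v^{1/n})'\ge c$.
\end{proof}

\begin{lem}[Compactness]\label{cpt}
Let $u_k$ be solutions in balls $B_{\rho_k}$, $\rho_k\to\infty$, with the same
universal constants. Assume that $0\in F(u_k)$, $\kappa_k\to0$ and
$A_k(0)\to A_0$. Then, along a subsequence:
\begin{enumerate}
\item $u_k\to u_0$ and $d_k\to d_0$ locally uniformly, and
$\dv(A_0\nabla u_0)=0$ in the set $\{d_0>0\}$, which contains $\{u_0\ne0\}$;
\item $u_k\to u_0$ in $H^1_{loc}$ and $\chi_{E_k}\to\chi_{E_0}$ in
$L^1_{loc}$, with $u_0\le0$ in $E_0$ and $u_0\ge0$ outside $E_0$;
\item $\mu_k\rightharpoonup\mu_0:=\dv(A_0\nabla u_0^+)$,
$\ |D\chi_{E_0}|\le C\mu_0$, and $|B_1\setminus E_0|>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the Ascoli-Arzel\`a theorem and interior estimates. The
convergence is $C^1$ on compact subsets of $\{d_0>0\}$. For large $k$, a
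connected compact subset of $\{d_0>0\}$ lies in a single phase of $u_k$. So,
along a subsequence, $\chi_{E_k}\to\chi_{E_0}$ locally uniformly in
$\{d_0>0\}$, where $E_0$ is a union of components of this set. On $\{d_0=0\}$
we have $\nabla u_0=0$ a.e. Hence (2) follows from \eqref{layer2}. For (3),
pass to the limit in the definition of $\mu_k$, in Proposition \ref{per} and
in Lemma \ref{dens}.
\end{proof}

When $u_k(x)=u(x_0+r_kx)/r_k$, with $x_0\in F$ and $r_k\to0$, we call $u_0$,
or the pair $(u_0,E_0)$, a \emph{blow-up} of $u$ at $x_0$.

\section{The proof of Theorems \ref{main} and \ref{flat}}

Flatness in measure does not prevent $u$ from vanishing on a large null set on
the positive side. The next lemma removes these zeros by passing to a smaller
scale.

\begin{lem}\label{half}
In Lemma \ref{cpt}, suppose that $E_0$ coincides a.e.\ with a half-space whose
boundary contains $0$. Then $0\in R(u_k)$ for all large $k$ in the
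subsequence.
\end{lem}

\begin{proof}
After a linear change of variables, $A_0=I$ and $E_0=\{x_n<0\}$ a.e. The
function $w=u_0^+$ is Lipschitz and vanishes in $\{x_n\le0\}$. By Lemma
\ref{cpt}(3),
\begin{equation}\label{low}
\Delta w\ge c\,\Hn\llcorner\{x_n=0\}.
\end{equation}
Set $m(r)=r^{-n-1}\int_{\p B_r}w\,x_n^+$. By Green's formula in the upper half
ball,
\[
m'(r)=r^{-n-1}\int_{B_r}x_n^+\,d(\Delta w)\ge0\qquad\text{for a.e. }r.
\]
So $m(0^+)$ exists. Let $w_1$ be a limit of $w(\rho_jx)/\rho_j$, with
$\rho_j\to0$. It is subharmonic and its function $m$ is constant. Therefore it
is harmonic in $\{x_n>0\}$. It is also Lipschitz and vanishes in
$\{x_n\le0\}$, so $w_1=\alpha x_n^+$ by Liouville's theorem. Inequality
\eqref{low} is scale invariant, hence $\alpha>0$.

We can thus fix $\rho\le r_0$ such that $w>0$ on
$\overline{B_\rho}\cap\{x_n\ge\bar\delta\rho\}$. For large $k$ we have $u_k>0$
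on this set. Next, suppose that $x\in B_\rho\cap\{x_n\le-\bar\delta\rho\}$ is
not in $E_k$. Then Lemma \ref{dens}, applied in $B_{\bar\delta\rho}(x)$, gives
\[
|B_{2\rho}\cap E_0\setminus E_k|\ge c(\bar\delta\rho)^n,
\]
which is false for large $k$. Hence Theorem \ref{DFS} applies to
$u_k(\rho x)/\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{per}, $E$ has locally finite perimeter. Clearly
$R(u)\subset\p^*E\subset F$. At a point of $\p^*E$ the rescalings of $E$
converge to a half-space, by De Giorgi's theorem \cite[Theorem 3.59]{AFP}. By
Lemma \ref{half}, such a point is regular. Thus $R(u)=\p^*E$ and
$\Hn\llcorner R(u)=|D\chi_E|\le C\mu$. The measure bound follows from
\eqref{growth}.

By Federer's theorem \cite[Theorem 3.61]{AFP}, $E$ has density $0$ or $1$ at
$\Hn$-a.e.\ point outside $\p^*E$. On $F$ the value $1$ is excluded by Lemma
\ref{dens}. Hence $\Hn(\Sigma(u))=0$.
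\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Otherwise there are solutions $u_k$ satisfying the hypothesis with
$\bar\eps=k^{-n}$, and non-regular points $x_k\in F(u_k)\cap B_{1/k}$. Let
$r_k=k^{-1/2}$. The negative phases of $u_k(x_k+r_kx)/r_k$ converge locally in
measure to $\{x_n<0\}$. This contradicts Lemma \ref{half}.
\end{proof}

\begin{rem}
So far the free boundary condition has entered only through Theorem \ref{DFS}
and Lemma \ref{nd}. Thus Theorems \ref{main} and \ref{flat} hold for Lipschitz
solutions with any law $|\nabla u^+|=G(|\nabla u^-|,\nu,x)$, $G\ge c_0>0$, for
which the analogue of Theorem \ref{DFS} is available.
\end{rem}

\section{The first variation}

In this section $u$ is a solution in $B_4$ with $0\in F$, and we work in
$B_1$.

\subsection{Two conservation laws}

Let $\xi$ range over the finite set of vectors $e_i$ and $e_i+e_j$. If $M$ is
a constant symmetric matrix and $\dv(M\nabla h)=0$, the fields
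\[
T[h]=\la M\nabla h,\nabla h\ra\,\xi-2h_\xi M\nabla h,\qquad
V[h]=h_\xi^2M\nabla h-2h\,h_\xi M\nabla h_\xi
\]
satisfy
\begin{equation}\label{cons}
\dv T[h]=0,\qquad \dv V[h]=-2h\la M\nabla h_\xi,\nabla h_\xi\ra .
\end{equation}
Since $A$ is only H\"older continuous, we apply these identities to local
replacements of $u$.

Take a Whitney family of balls $B^j=B_{\rho_j}(y_j)$, $\rho_j=d(y_j)/2$, with
bounded overlap. Take a smooth partition of unity $\{\zeta_j\}$ of
$B_1\setminus F$, with $\zeta_j$ supported in $\frac12B^j$ and
$|\nabla\zeta_j|\le C/\rho_j$. We keep only the balls which meet $B_1$. Each
of them lies in $B_3$ and in a single phase. Intersecting balls have
comparable radii. Let $A_j=A(y_j)$ and let
\[
\dv(A_j\nabla h_j)=0\ \text{ in }B^j,\qquad h_j=u\ \text{ on }\p B^j.
\]
Using $M=A_j$ for $h_j$, define in $B_1\setminus F$
\begin{gather*}
T_\xi=\sum_j\zeta_jT[h_j]-\chi_E\,\xi,\qquad
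V_\xi=\sum_{B^j\subset\{u>0\}}\zeta_jV[h_j],\\
q_\xi=2\sum_{B^j\subset\{u>0\}}\zeta_j\,h_j
\la A_j\nabla(h_j)_\xi,\nabla(h_j)_\xi\ra .
\end{gather*}
By the maximum principle, $q_\xi\ge0$. We also set
\[
a_j^2=\fint_{B^j}|\nabla u|^2,\qquad
g=\sum_j\big(\rho_j^{\bar\gamma-1}a_j^2+1\big)\chi_{B^j}.
\]
All these functions are extended by zero on $F$. Summing \eqref{layer2} over
dyadic values of $t$,
\begin{equation}\label{g}
\int_{B_1}g\le C\int_{B_3\setminus F}\big(d^{\bar\gamma-1}|\nabla u|^2+1\big)
\le C.
\end{equation}

\begin{lem}\label{divlem}
We have $q_\xi\in L^1_{loc}(B_1)$. There are bounded Borel functions
$b_\xi,c_\xi$ on $F$ such that, as distributions in $B_1$,
\begin{equation}\label{divs}
\dv T_\xi=b_\xi\,\mu+\tau_\xi,\qquad
\dv V_\xi=c_\xi\,\mu-q_\xi+\tau'_\xi,
\end{equation}
where $\tau_\xi,\tau_\xi'$ are functions bounded by $C\kappa g$. Moreover, if
$X$ is Lipschitz and vanishes outside $B_1$,
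\begin{equation}\label{IT}
\Big|I_u(X)-\sum_i\int\la T_{e_i},\nabla X_i\ra\Big|\le C\kappa\Lip(X).
\end{equation}
\end{lem}

\begin{proof}
In $B^j$ we have $\dv(A_j\nabla(u-h_j))=\dv((A_j-A)\nabla u)+f$. Hence
\begin{equation}\label{repl}
\fint_{B^j}|\nabla(u-h_j)|^2+\rho_j^{-2}|u-h_j|^2
\le C\kappa^2\big(\rho_j^{\bar\gamma}a_j+\rho_j\big)^2 .
\end{equation}
In $\frac12B^j$ we have
\[
|h_j|\le C\rho_j,\qquad |\nabla h_j|+\rho_j|D^2h_j|\le Ca_j\le C.
\]
These estimates give \eqref{IT}, and also
\begin{equation}\label{size}
|T_\xi|+|V_\xi|\le C\sum_j\zeta_j\fint_{B^j}\EE .
\end{equation}

Let $x\in\frac12B^j\cap\frac12B^k$. In a ball of radius $c\rho_j$ around $x$,
the difference $z=h_j-h_k$ solves
$\dv(A_j\nabla z)=\operatorname{tr}((A_k-A_j)D^2h_k)$. By \eqref{repl} and
interior estimates, at $x$,
\[
\rho_j^{-1}|z|+|\nabla z|+\rho_j|D^2z|
\le C\kappa\big(\rho_j^{\bar\gamma}(a_j+a_k)+\rho_j\big).
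\]
Consequently, at $x$,
\[
|T[h_j]-T[h_k]|+|V[h_j]-V[h_k]|
\le C\kappa\big(\rho_j^{\bar\gamma}(a_j^2+a_k^2)+\rho_j\big).
\]
Since $\sum_j\nabla\zeta_j=0$, it follows from \eqref{cons} that
\[
|\dv T_\xi|+|\dv V_\xi+q_\xi|\le C\kappa g\qquad\text{in }B_1\setminus F.
\]

Now let $Y$ be $T_\xi$ or $V_\xi$, let $\varphi\in C^1_c(B_1)$, and let
$\eta_t=\min\{(d/t-1)^+,1\}$. Then
\begin{equation}\label{cut}
-\int\eta_t\la Y,\nabla\varphi\ra
=\int\eta_t\,\varphi\dv Y+\int\varphi\la Y,\nabla\eta_t\ra .
\end{equation}
If $\frac12B^j$ meets $\{d<2t\}$, then $B^j\subset\{d<4t\}$. So by
\eqref{size}, \eqref{layer1} and the continuity of $\varphi$,
\[
\limsup_{t\to0}\Big|\int\varphi\la Y,\nabla\eta_t\ra\Big|
\le C\int|\varphi|\,d\mu .
\]
Taking $Y=V_\xi$ and $\varphi\ge0$, monotone convergence shows that $q_\xi$ is
locally integrable. Then the first two integrals in \eqref{cut} converge as
$t\to0$. The third one therefore converges to a linear functional of $\varphi$
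which is bounded in the $L^1(\mu)$ norm. This is \eqref{divs}.
\end{proof}

These fields pass to the limit under blow-up. Let $(u_0,E_0)$ be a blow-up at
$x_0$ along $r_k$. On compact subsets of $\{d_0>0\}$, the rescaled functions
$h_j$ approach $u_0$ in $C^2$ on the rescaled balls $\frac12B^j$. This follows
from \eqref{repl} and interior estimates. The contribution of $\{d_k<t\}$ is
locally $O(t)$, by \eqref{size} and \eqref{layer2}. Hence, with $M=A(x_0)$,
\begin{equation}\label{conv}
T_\xi(x_0+r_k\,\cdot)\to T[u_0]-\chi_{E_0}\xi,\qquad
V_\xi(x_0+r_k\,\cdot)\to V[u_0]\chi_{\{u_0>0\}}
\end{equation}
in $L^1_{loc}$. Similarly, for every $\rho>0$,
\begin{equation}\label{convq}
\int_{B_\rho\cap\{u_0>0\}}u_0|\nabla(u_0)_\xi|^2
\le C\liminf_{k\to\infty}r_k^{1-n}\int_{B_{\rho r_k}(x_0)}q_\xi .
\end{equation}

It remains to compute $b_\xi$. For $\mu$-a.e.\ $x_0$ and all $\xi$,
\begin{equation}\label{leb}
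\int_{B_r(x_0)}\big(|b_\xi-b_\xi(x_0)|+|c_\xi-c_\xi(x_0)|\big)d\mu
=o\big(\mu(B_r(x_0))\big).
\end{equation}

\subsection{Non-degenerate case}

Let $N$ be the set of points $x\in F\cap B_1$ such that
$\limsup_{r\to0}\theta(x,r)>0$. It contains the regular points and the wedge
points. By \eqref{growth} and \cite[Theorem 2.56]{AFP}, $\mu$ and $\Hn$ have
the same null sets in $N$. Since $g$ and $q_\xi$ are locally integrable,
\begin{equation}\label{small}
\int_{B_r(x_0)}(g+q_\xi)=o(r^{n-1})
\end{equation}
for $\Hn$-a.e.\ $x_0$ \cite[Section 2.4.3]{EG}. Suppose that \eqref{leb} and
\eqref{small} hold at $x_0$. By \eqref{divs}, \eqref{conv} and \eqref{convq},
every blow-up at $x_0$ satisfies $D^2u_0=0$ in $\{u_0>0\}$, and
\begin{equation}\label{lim}
\dv\big(T[u_0]-\chi_{E_0}\xi\big)=b_\xi(x_0)\,\mu_0,\qquad
\dv\big(V[u_0]\chi_{\{u_0>0\}}\big)=c_\xi(x_0)\,\mu_0 .
\end{equation}

\begin{lem}\label{nondeg}
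We have $b_\xi=0$ at $\mu$-a.e.\ point of $R(u)\cap B_1$. Moreover
$\mu$-a.e.\ point of $N\setminus R(u)$ is a wedge point, at which
$b_\xi=-(\alpha-\beta)\la\xi,\nu\ra$.
\end{lem}

\begin{proof}
Near a regular point, $u$ is $C^1$ up to $F$ from both sides, and the free
boundary condition holds classically. Indeed, each of the two inequalities
holds on the dense set of points having a tangent ball on the appropriate
side, as one sees by testing with piecewise linear functions of the signed
distance to that ball. So the blow-up is a two-plane solution. For it, the
left hand side of the first equation in \eqref{lim} vanishes, while
$\mu_0\ne0$. This proves the first claim.

Now let $x_0\in N\setminus R(u)$ satisfy \eqref{leb} and \eqref{small}. By
Theorem \ref{main} we may assume that $E$ has density zero at $x_0$. Then
every blow-up has $E_0=\emptyset$ and $u_0\ge0$.\smallskip

\textbf{Step 1 -- The profile.} Let $u_0\not\equiv0$ be a blow-up. It is
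affine on each component of $\{u_0>0\}$, and $u_0(0)=0$. So each component is
a half-space, and there are at most two. Consider the boundary hyperplane of
one of them, with unit normal $\nu$. Let $\alpha$ be the slope of $u_0$ on the
side of $\nu$ and $\beta$ the slope on the other side, with $\nu$ oriented so
that $\alpha\ge\beta$. On this hyperplane
$\mu_0=\la A(x_0)\nu,\nu\ra(\alpha+\beta)\Hn$. Computing the jumps of the
normal components in \eqref{lim}, we obtain
\begin{equation}\label{bc}
b_\xi(x_0)=-(\alpha-\beta)\la\xi,\nu\ra,\qquad
c_\xi(x_0)=(\alpha^2-\alpha\beta+\beta^2)\la\xi,\nu\ra^2 .
\end{equation}
Two distinct hyperplanes would both have $\beta=0$, with opposite normals.
This contradicts the first equation, so there is only one.

The equations \eqref{bc} determine $\nu\otimes\nu$, $(\alpha-\beta)\nu$ and
$\alpha\beta$. Hence they determine the function
\[
P(x)=\alpha\la x,\nu\ra^++\beta\la x,\nu\ra^-,
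\]
independently of the blow-up. We conclude that every blow-up is either zero or
of the form $P(x-s\nu)$ with $s\ge0$, where $s=0$ unless $\beta=0$. Some
blow-up is nonzero, since $x_0\in N$.\smallskip

\textbf{Step 2 -- Uniqueness.} Let $S(r)=r^{-1}\sup_{B_r(x_0)}u$. The
corresponding function for a blow-up is $S_0(\rho)=\alpha(1-s/\rho)^+$, where
$s=\infty$ for the zero blow-up. Thus $\limsup_{r\to0}S(r)=\alpha$.

Suppose that $\liminf_{r\to0}S(r)<t'<t<\alpha$. Choose $r_k'\to0$ with
$S(r_k')<t'$, and let $r_k$ be the largest $r<r_k'$ with $S(r)=t$. Then
$S\le t$ on $[r_k,r_k']$. Since $rS(r)$ is nondecreasing, $r_k'/r_k\ge t/t'$.
A blow-up along $r_k$ has $S_0(1)=t$ and $S_0(t/t')\le t$. This is impossible,
because $S_0$ is strictly increasing where $0<S_0<\alpha$.

Hence $S(r)\to\alpha$, and every blow-up equals $P$. So $x_0$ is a wedge
point, and $b_\xi(x_0)$ is given by \eqref{bc}.
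\end{proof}

\subsection{Degenerate case}

We do not claim that $\mu$ vanishes outside $N$. What we use is that, at such
points, $\EE$ is of higher order than the density of $\mu$.

\begin{lem}\label{deg}
We have $b_\xi=0$ at $\mu$-a.e.\ point of $(F\cap B_1)\setminus N$.
\end{lem}

\begin{proof}
The measure $g\,dx$ vanishes on $F$, so it is singular with respect to $\mu$.
By the Besicovitch differentiation theorem, $\mu$-a.e.\ $x_0$ satisfies
\eqref{leb} and
\begin{equation}\label{bes}
\int_{B_r(x_0)}g=o\big(\mu(B_r(x_0))\big),\qquad
\liminf_{r\to0}r^{-n}\mu(B_r(x_0))>0 .
\end{equation}
Fix such a point outside $N$ and drop it from the notation. In this proof,
constants may depend on $x_0$. We have $\theta(r)\to0$ and $\theta(r)\ge cr$.

There are arbitrarily small $\rho$ with $\theta^*(16\rho)\le256\,
\theta^*(\rho)$, since otherwise $\theta^*(\rho)=O(\rho^2)$. For such $\rho$,
choose $r\le\rho$ with $\theta(r)\ge\theta^*(\rho)/2$. This gives a sequence
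of radii $r\to0$ along which
\[
\theta^*(16r)\le512\,\theta(r).
\]
For these radii, Lemma \ref{green} gives $\sup_{B_{8r}}u^+\le Cr\theta(r)$. By
the Caccioppoli inequality,
\[
\int_{B_{4r}}|\nabla u^+|^2\le Cr^n\theta(r)^2 .
\]
By the relative isoperimetric inequality, Lemma \ref{dens} and Proposition
\ref{per},
\[
|E\cap B_{4r}|\le C\mu(B_{4r})^{\frac n{n-1}}\le Cr^n\theta(r)^{\frac n{n-1}}.
\]
Since $\EE\le|\nabla u^+|^2+C\chi_E$, we deduce that
$\int_{B_{4r}}\EE=o(r\mu(B_r))$.

Test the first equation in \eqref{divs} with a function $\varphi$ such that
$\chi_{B_r}\le\varphi\le\chi_{B_{2r}}$ and $|\nabla\varphi|\le C/r$. If
$\frac12B^j$ meets $B_{2r}$, then $B^j\subset B_{4r}$. So \eqref{size} and
\eqref{bes} give
\[
\Big|\int\varphi\,b_\xi\,d\mu\Big|
\le\frac Cr\int_{B_{4r}}\EE+C\int_{B_{2r}}g=o(\mu(B_{2r})).
\]
As $\mu(B_{2r})\le C\mu(B_r)$, it follows from \eqref{leb} that
$b_\xi(x_0)=0$.
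\end{proof}

\begin{proof}[Proof of Theorem \ref{var}]
Each wedge point is the vertex of a truncated open cone contained in
$\{u>0\}$, and so disjoint from $W(u)$. Hence $W(u)$ is covered by countably
many Lipschitz graphs. At a wedge point, the $(n-1)$-dimensional density of
$\mu$ exists and equals $\la A\nu,\nu\ra(\alpha+\beta)$. Since $\mu\ll\Hn$,
differentiating on each graph we get
\[
\mu\llcorner W(u)=\la A\nu,\nu\ra(\alpha+\beta)\,\Hn\llcorner W(u).
\]
By Lemmas \ref{nondeg} and \ref{deg}, in $B_1$,
\[
b_\xi\,\mu=-\la A\nu,\nu\ra(\alpha^2-\beta^2)\la\xi,\nu\ra\,\Hn\llcorner W(u).
\]
The theorem now follows from \eqref{divs}, \eqref{IT} and \eqref{g}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corvar}]
The equivalence follows from Theorem \ref{var} with $\kappa=0$, by rescaling
and a partition of unity. Now let $u\ge0$ be balanced and set $\chi=1-\chi_E$.
Then $u$ is Lipschitz and is $C^2$ where positive, $\chi$ takes values in
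$\{0,1\}$, $\chi\ge\chi_{\{u>0\}}$, and
\[
\int(|\nabla u|^2+\chi)\dv X-2\la DX\nabla u,\nabla u\ra=0
\]
for all Lipschitz $X$ with compact support. That is, $(u,\chi)$ is a
variational solution in the sense of \cite{KW}. For such pairs,
\cite[Theorem 1.2]{KW} states that $\p\{u>0\}$ is countably rectifiable and
has locally finite $\Hn$ measure.
\end{proof}

\section{The proof of Theorem \ref{sing}}

In this section $u$ is balanced. This property is preserved by rescalings and
by linear changes of variables. Let $\phi=(1-|x|^2)^+$. For a Lipschitz
function $v$ and a measurable set $G$, consider the following averaged form of
the Weiss energy \cite{W1}:
\[
\Phi(v,G)=\int_{B_1}\big(|\nabla v|^2-\chi_G\big)\phi-2v^2 .
\]
For $y\in F$ set
\[
u_{y,r}(x)=r^{-1}u\big(y+rA(y)^{1/2}x\big),\qquad
\Phi_u(y,r)=\Phi\big(u_{y,r},\Omega^-(u_{y,r})\big).
\]

\begin{prop}\label{weiss}
For small $r$, locally uniformly in $y\in F$,
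\[
r\,\p_r\Phi_u(y,r)
=4\int_{B_1}\big(\la x,\nabla u_{y,r}\ra-u_{y,r}\big)^2+O(r^{\bar\gamma}).
\]
\end{prop}

\begin{proof}
Let $v=u_{y,r}$, $G=\Omega^-(v)$ and $X=\phi\,x$. Differentiating,
\[
r\,\p_r\Phi_u=-\int\big(|\nabla v|^2-\chi_G\big)\dv X
-4\int_{B_1}v\big(\la x,\nabla v\ra-v\big).
\]
The function $v$ is a balanced solution of a problem with
$\kappa\le Cr^{\bar\gamma}$, whose matrix equals $I$ at the origin. By Theorem
\ref{var},
\[
\int\big(|\nabla v|^2-\chi_G\big)\dv X
=\int_{B_1}\big(2\phi|\nabla v|^2-4\la x,\nabla v\ra^2\big)+O(r^{\bar\gamma}).
\]
Testing the equation with $\phi v$ in $\{v>0\}$ and in $\{v<0\}$,
\begin{equation}\label{outer}
\int_{B_1}\phi|\nabla v|^2=2\int_{B_1}v\la x,\nabla v\ra+O(r^{\bar\gamma}).
\end{equation}
The three identities together give the claim.
\end{proof}

It follows that $\Theta(y)=\lim_{r\to0}\Phi_u(y,r)$ exists, and that every
blow-up $u_0$ is homogeneous of degree one. Choose coordinates in which
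$A(y)=I$. By \eqref{outer} and homogeneity, every blow-up at $y$ satisfies
\[
\Theta(y)=\Phi(u_0,E_0)=-\int_{E_0}\phi .
\]
If $y\in\Sigma(u)$, the right hand side is negative for some blow-up. Hence
$|E_0|>0$ for all blow-ups at $y$.

\begin{lem}\label{2d}
If $y\in\Sigma(u)$, no blow-up $u_0$ at $y$ is invariant under the
translations of an $(n-2)$-dimensional subspace.
\end{lem}

\begin{proof}
Otherwise $u_0$ is a function of two variables, homogeneous of degree one and
harmonic where it is positive. So each component of $\{u_0>0\}$ is a
half-space, on which $u_0$ is linear. Both $E_0$ and its complement have
positive measure. By Lemma \ref{cpt}(3), $\mu_0\ne0$, so there is at least one
such half-space. There is only one, since $u_0\le0$ in $E_0$. Then $\mu_0$,
and with it $D\chi_{E_0}$, is supported on the boundary hyperplane. Thus $E_0$
is a.e.\ the opposite half-space, and $y$ is regular by Lemma \ref{half}.
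\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
For $n=2$, Lemma \ref{2d} says that $\Sigma(u)=\emptyset$. For $n\ge3$ we use
the Almgren-Federer dimension reduction, in the form given in
\cite[Section 3.4]{S}.

We claim that for each $y\in\Sigma(u)$ and $\eps>0$ there is $\eta>0$ such
that, for all $r<\eta$, the set
\[
\{y'\in F\cap B_r(y):\ \Theta(y')\ge\Theta(y)-\eta\}
\]
lies within distance $\eps r$ of an $(n-3)$-plane through $y$.

We may assume that $A(y)=I$. If the claim fails along $r_k,\eta_k\to0$, take a
blow-up $(u_0,E_0)$ along $r_k$. Let $Z$ be the subspace of directions in
which $u_0$ is invariant. By Lemma \ref{2d}, $\dim Z\le n-3$. So, along a
subsequence, there are $y_k\in F\cap B_{r_k}(y)$ with
\[
\Theta(y_k)\ge\Theta(y)-\eta_k,\qquad (y_k-y)/r_k\to z\notin Z .
\]
For $\rho>1$, $\Phi_u(y_k,\rho r_k)$ converges to the energy of $(u_0,E_0)$
with center $z$ and radius $\rho$. This differs by at most $C/\rho$ from the
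energy with center $0$, which is $\Theta(y)$. Integrate Proposition
\ref{weiss} at $y_k$ over $(0,\rho r_k)$ and let $k\to\infty$. We get
\[
\int_0^\rho\frac{ds}{s^{n+3}}\int_{B_s(z)}
\big(\la x-z,\nabla u_0\ra-u_0\big)^2\le\frac C\rho .
\]
Letting $\rho\to\infty$ gives $\la x-z,\nabla u_0\ra=u_0=\la x,\nabla u_0\ra$.
Hence $z\in Z$, a contradiction. The claim is proved.

Fix $s>n-3$. Choose $\eps$ so small that the $\eps$-neighborhood of an
$(n-3)$-plane in $B_1$ is covered by $m$ balls of radius $\eps$, with
$m(2\eps)^s\le1/2$. For integers $i\ge1$ and $l$, let $\Sigma_{i,l}$ be the
set of $y\in\Sigma(u)$ such that the claim holds with $\eta=1/i$ and
$l\le i\,\Theta(y)<l+1$. These sets cover $\Sigma(u)$. If $y\in\Sigma_{i,l}$
and $r<1/i$, then $\Sigma_{i,l}\cap B_r(y)$ is covered by $m$ balls of radius
$2\eps r$ centered on $\Sigma_{i,l}$. Iterating, we find
$\mathcal H^s(\Sigma_{i,l})=0$.

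Finally, suppose that $\Omega^-(u)$ has positive upper density at each point
of $F$. Then $W(u)=\emptyset$, so $u$ is balanced, and
$F\setminus R(u)=\Sigma(u)$.
\end{proof}

\section{Two examples}

The points where $\Omega^-(u)$ has density zero may form a large set. In both
examples $A\equiv I$, $\Omega=B_1$ and $u\ge0$.

\begin{exa}\label{ex1}
Let $K\subset[-1,1]$ be a Cantor set of positive length containing $\pm1$. Set
$u=0$ for $x_1\in K$. For $x_1$ in a gap $(a,a+\ell)$ of $K$, set
\[
u(x)=\frac\ell\pi\,e^{\pi(x_2-1)/\ell}\sin\frac{\pi(x_1-a)}\ell .
\]
Then $u$ is harmonic where positive. Also $\Lip(u)\le1$, which gives the
condition for test functions from below. Since $\Omega^-(u)=\emptyset$, no
test function touches from above. So $u$ is a solution with $f\equiv0$, and
$F(u)=B_1\cap\{x_1\in K\}$ has positive Lebesgue measure. In accordance with
Corollary \ref{corvar}, $u$ is not balanced: the ends of the gaps give wedge
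points with $\beta=0$.
\end{exa}

\begin{exa}\label{ex2}
Take disjoint balls $B_{r_i}(x_i)\subset B_1$, $r_i\le1/2$, with dense union,
such that $K=B_1\setminus\bigcup_iB_{r_i}(x_i)$ has positive measure. Let
$\zeta$ be smooth, equal to $1$ on $[0,1/2]$, positive on $[0,1)$ and zero on
$[1,\infty)$. Let $\rho_i=r_i^3$. For $\rho_i<|x-x_i|<r_i$ set
\[
u(x)=\zeta\Big(\frac{|x-x_i|}{r_i}\Big)
\int_{\rho_i}^{|x-x_i|}\Big(\frac{\rho_i}t\Big)^{n-1}dt ,
\]
and set $u=0$ elsewhere. The integral is harmonic and is at most $Cr_i^2$.
Hence $\Delta u$ is bounded in $\{u>0\}$, and $u\le C\dist(\cdot,K)^2$. We
take $f=\Delta u$ in $\{u>0\}$ and $f=0$ elsewhere.

We have $\Omega^-(u)=\bigcup_iB_{\rho_i}(x_i)$, and the free boundary
condition holds classically on the spheres $\p B_{\rho_i}(x_i)$. At a point of
$K$, a test function from below has $\nabla v^+=0$, and no test function
touches from above. So $u$ is a solution. It has no wedge points, hence it is
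balanced. However $\p\Omega^-(u)$ contains
$K\setminus\bigcup_i\p B_{r_i}(x_i)$, which has positive Lebesgue measure.
\end{exa}

\section{Application to the Prandtl-Batchelor model}

We first prove the planar theorem.

\begin{proof}[Proof of Theorem \ref{plane}]
\textbf{Step 1 -- Non-degeneracy.} Let $x$ vary in a compact subset of $F$.
Both phases are open and connected, and $x$ is in the closure of each. So
every small circle centered at $x$ contains an arc of each phase. Slicing in
polar coordinates gives $|D\chi_E|(B_r(x))\ge2r$. By Proposition \ref{per},
\[
\mu(B_r(x))\ge cr
\]
for small $r$, uniformly in $x$. Consequently every blow-up has $\mu_0\ne0$,
and the rescaled free boundaries converge to the support of $\mu_0$, locally
in the Hausdorff distance.\smallskip

\textbf{Step 2 -- No pinching.} We claim that there is no point of $F$ at
which $E$ has density zero and, for every blow-up, the support of $\mu_0$ is a
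line through the origin.

Suppose that $0$ is such a point, and fix a small $\eps>0$. By Step 1, for all
$r_k=2^{-k}$ with $k\ge k_0$, there is a line $\ell_k$ through $0$ such that
$F\cap B_{r_k}$ and $\ell_k\cap B_{r_k}$ are within Hausdorff distance
$\eps r_k$. The two components of
$\{x\in B_{r_k}:\dist(x,\ell_k)>\eps r_k\}$ do not meet $F$. As $E$ has
density zero, they both lie in $\{u>0\}$ if $k_0$ is large.

We can choose unit normals $\nu_k$ to $\ell_k$ with
$|\nu_k-\nu_{k+1}|\le C\eps$. Interpolate along short arcs to get a continuous
unit vector $\nu(s)$ with $\nu(r_k)=\nu_k$. The two curves $\pm s\,\nu(s)$,
$0<s\le r_{k_0+1}$, lie in $\{u>0\}$. Join their outer ends by a path in the
connected set $\{u>0\}$, and add the origin. We obtain a closed curve $\Gamma$
which does not meet $E$.

For large $k$, the joining path misses $\overline{B_{r_k}}$. Then, after a
homeomorphism which rotates each circle about $0$, $\Gamma$ crosses $B_{r_k}$
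once, along a diameter. So $\Gamma$ cuts $B_{r_k}$ into two open parts, on
which its winding numbers differ by one. Each part contains a point of $F$,
close to one of the two points of $\ell_k\cap\p B_{3r_k/4}$. Since
$F\subset\p E$, each part contains a point of $E$. But $E$ is connected and
misses $\Gamma$, so the winding number is constant on $E$. This contradiction
proves the claim.\smallskip

\textbf{Step 3 -- Conclusion.} By Step 2 there are no wedge points. So $u$ is
balanced, and $\Sigma(u)=\emptyset$ by Theorem \ref{sing}. Suppose that
$x_0\in F\setminus R(u)$. Then $E$ has density zero at $x_0$, so every blow-up
is nonnegative. It is homogeneous of degree one by Proposition \ref{weiss},
and nonzero by Step 1. As in Lemma \ref{2d}, it is linear on one or two
half-planes and zero elsewhere. Thus the support of $\mu_0$ is a line,
contradicting Step 2.
\end{proof}

In the model of Batchelor \cite{B}, an eddy of constant vorticity is separated
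from an irrotational flow by a vortex sheet. Let $\Omega\subset\R^2$ be
bounded and simply connected, and let $m,\omega,\sigma$ be positive constants.
The stream function $u\in C(\overline\Omega)$ solves
\begin{equation}\label{PB}
\begin{cases}
\Delta u=0\ \text{ in }\Omega^+(u),\qquad
\Delta u=\omega\ \text{ in }\Omega^-(u),\\
|\nabla u^+|^2-|\nabla u^-|^2=\sigma\ \text{ on }F(u),\qquad
u=m\ \text{ on }\p\Omega .
\end{cases}
\end{equation}
By the strong maximum principle, $\Omega^-(u)=\{u<0\}$. We say that $u$ has a
\emph{single eddy} if this set is nonempty and connected, and its boundary is
$F(u)$.

Viscosity solutions of \eqref{PB} are locally Lipschitz \cite{CJK}. In
\cite{DFS2}, regularity of the sheet is proved for Acker's convex solutions,
and almost everywhere for the Perron solution. We can now treat every
solution, with no condition on the constants.

\begin{thm}
Let $u$ be any viscosity solution of \eqref{PB}. Then $\{u<0\}$ has finite
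perimeter, and $F(u)$ is a $C^{1,\gamma}$ curve near every point of its
reduced boundary. If $u$ has a single eddy, then $u$ is a classical solution:
$F(u)$ is one closed $C^{1,\gamma}$ curve, $u$ is $C^1$ up to it from both
sides, and the jump condition holds at each of its points.
\end{thm}

\begin{proof}
The function $u/\sqrt\sigma$ solves \eqref{FB} with $A\equiv I$ and
$f=\omega\sigma^{-1/2}\chi_{\{u<0\}}$. The set $\{u\le0\}$ is compact in
$\Omega$. So the first statement follows from Theorem \ref{main}.

Since $\Omega$ is simply connected, there is a compact set $K\subset\Omega$
which contains $\{u\le0\}$ and has connected complement in $\Omega$. By the
maximum principle, no component of $\{u>0\}$ is contained in $K$. Hence
$\{u>0\}$ is connected. If $u$ has a single eddy, Theorem \ref{plane} shows
that $F(u)$ is a finite disjoint union of closed $C^{1,\gamma}$ curves. There
is only one curve, because $\Omega\setminus F(u)$ has two components. The
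remaining assertions hold at every regular point, as noted in the proof of
Lemma \ref{nondeg}.
\end{proof}

\end{document}
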